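# Stability of solitary interfacial gravity waves in spite of the Kelvin–Helmholtz instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Euler equations for two stably stratified layers between rigid walls, without interfacial tension. The initial value problem is ill-posed in Sobolev spaces, and every solitary wave carries a velocity jump. We prove that the small solitary waves are nevertheless stable in spaces of analytic functions. The linearized equations are solvable for all time with a single, small loss in the radius of analyticity. They are asymptotically stable in an exponentially weighted norm and have no unstable eigenvalue. For the nonlinear equations, a perturbation of relative size $\varepsilon$ exists and remains $O(\varepsilon)$ during $c/\varepsilon$ units of the Korteweg–de Vries time, uniformly in the amplitude of the wave. During this time it decays exponentially on and ahead of the wave. The proof uses a radius of analyticity which increases across the wave.

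## 1. Introduction

The subject of this paper is the stability of solitary waves on the interface between two layers of water. Let $t$ be the time, $x$ the horizontal coordinate, and $z$ the vertical one. The layers $\zeta(x,t)<z<h_1$ and $-h_2<z<\zeta(x,t)$ are filled with incompressible and inviscid fluids of densities $0<\rho_1<\rho_2$. The flows are irrotational, the walls are rigid, and there is no interfacial tension. As in V. Duchêne and T. Iguchi [7], we call the corresponding Euler equations the full model.

A jump $v$ of the tangential velocity amplifies short waves of wave number $k$ at a rate proportional to $|vk|$. This Kelvin–Helmholtz instability makes the full model ill-posed in Sobolev spaces; see T. Iguchi, N. Tanaka, and A. Tani [10], V. Kamotski and G. Lebeau [12], and D. Lannes [14]. Analytic solutions exist locally in time, as shown for unbounded layers by C. Sulem and P.-L. Sulem [19]. However, such a construction consumes the radius of analyticity at a rate which is at least comparable to the jump. Near a given wave, the existence time that it provides does not grow as the perturbation tends to zero. One response is to replace the full model by a well-posed one, and it is shown in [7] that the Kakinuma model has a stabilizing effect which fades as its order increases. This leaves open whether the coherent waves described by such models are stable as solutions of the full model.

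Solitary waves of the full model were constructed by C. J. Amick and R. E. L. Turner [1], among others. T.-C. Jo and W. Choi [11] found that their counterparts in a strongly nonlinear long wave model suffer from the Kelvin–Helmholtz instability. T. Kataoka [13] studied their linear stability by formal asymptotic analysis. R. M. Chen and S. Walsh [5] proved conditional orbital stability in the presence of strong interfacial tension, and excluded the case without tension because of the ill-posedness. For a single fluid, where the problem is well-posed, R. L. Pego and S.-M. Sun [16] proved linear asymptotic stability of small solitary gravity waves. To our knowledge, no stability theorem, linear or nonlinear, has been available for solitary waves of the full model.

We prove such theorems for waves of small amplitude $\delta^2$ and width $\delta^{-1}$. The mechanism is as follows. A short wave hardly moves relative to the fluid, whereas the solitary wave passes it at a speed close to $1$. The short wave is therefore amplified only once, by a factor at most
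$$
\exp\Big(C|k|\int|v|\,dx\Big)\le\exp(C'\delta|k|).
$$
This costs a strip of analyticity of width $O(\delta)$, however long we wait. To make this rigorous, we work in a complex domain which is slightly wider ahead of the wave than behind it. On its boundary, the transport relative to the wave becomes a dissipation of order one in derivatives, located where the velocity jump is. The low frequencies are then controlled by the linearized Korteweg–de Vries (KdV) equation.

Several ingredients come from earlier work. The exponential weight and the decay estimate for the KdV equation are due to R. L. Pego and M. I. Weinstein [17], and the use of the KdV limit follows G. Friesecke and R. L. Pego [9] and [16]. Domains of analyticity of variable width were used for the Muskat problem by A. Castro, D. Córdoba, C. Fefferman, and F. Gancedo [4]. The idea that shear instabilities of internal solitary waves are convective is familiar for continuous stratification; see R. Camassa and C. Viotti [3].

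Our linear results are global in time. The nonlinear result is not: its time span tends to infinity as the perturbation tends to zero, but we do not follow the radiation left behind the wave forever.

In Section 2 we formulate the problem and state the results. Section 3 treats the dispersion relation and the KdV limit. In Section 4 we estimate the nonlocal operators on complex curves, and in Section 5 we construct the solitary waves with the bounds that we need. Section 6 contains the energy estimates. We prove the nonlinear theorem in Section 7 and the linear theorems in Section 8.

**Notation.** We put $\partial=\partial_X$, $D=-i\partial$, and $\langle\xi\rangle=(1+\xi^2)^{1/2}$. The space $\mathcal H^j_\sigma$ consists of the functions holomorphic in $|\operatorname{Im}X|<\sigma$ and real on $\mathbf R$, with the norm $\sup_{|\theta|<\sigma}\|f(\cdot+i\theta)\|_{H^j}$. Constants in $\lesssim$ and $\simeq$ are independent of $\delta$, of the time, and of the size of the perturbation.

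## 2. Full model and stability theorems

We choose the units of mass, length, and time so that, with $\mathsf g$ the gravitational constant,
$$
(\rho_2-\rho_1)\mathsf g=1,\qquad \frac{\rho_1}{h_1}+\frac{\rho_2}{h_2}=1,\qquad \rho_1h_1+\rho_2h_2=6 .
$$
Throughout the paper we assume that the depth ratio is not critical:
$$
\nu:=\frac{\rho_2}{h_2^2}-\frac{\rho_1}{h_1^2}\ne0 .
$$

Let $\Phi_j$ be the velocity potentials, $u_j=\partial_x(\Phi_j|_{z=\zeta})$, and $\gamma=u_2-u_1$. Our unknowns are $\zeta$ and $u=\rho_2u_2-\rho_1u_1$, the derivative of the canonical variable of T. B. Benjamin and T. J. Bridges [2].

For flows decaying at infinity the stream function vanishes on both walls. It is the single layer potential of $\gamma$ for the Green function
$$
G(x-x',z,z')=\frac1{4\pi}\log\frac{\cosh\frac{\pi(x-x')}H-\cos\frac{\pi(z+z'+2h_2)}H}{\cosh\frac{\pi(x-x')}H-\cos\frac{\pi(z-z')}H},\qquad H=h_1+h_2 .
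$$
With the kernels evaluated at $z=\zeta(x)$, $z'=\zeta(x')$, the flux $q$ in the lower layer and the functions $u_j$ are
$$
q=\int G\,\gamma(x')\,dx',\qquad u_j=\frac{(-1)^j}2\gamma+{\rm p.v.}\!\int\big(G_z-\zeta_x(x)G_x\big)\gamma(x')\,dx'. \tag{2.1}
$$
For small $\zeta$, these relations determine $\gamma$, $q$, and $u_j$ from $(\zeta,u)$; see Lemma 4.2. The kinematic condition and Bernoulli's equations give the full model in the form
$$
\partial_t\zeta+\partial_xq=0,\qquad \partial_tu+\partial_x(\zeta+B)=0, \tag{2.2}
$$
where
$$
B=\sum_{j=1,2}\frac{(-1)^j\rho_j}2\Big(u_j^2-\frac{(\zeta_xu_j-q_x)^2}{1+\zeta_x^2}\Big).
$$

We introduce the KdV scaling $X=\delta(x-t)$, $\tau=\delta^3t$, $(\zeta,u)=\delta^2U(X,\tau)$, and write $(q,\zeta+B)=\delta^4F(U)$. Then (2.2) becomes, without any approximation,
$$
\partial_\tau U=\partial\big(\delta^{-2}U-F(U)\big). \tag{2.3}
$$
A wave $Q_s(X-s\tau)$, whose physical speed is $1+\delta^2s$, satisfies
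$$
(\delta^{-2}+s)Q_s=F(Q_s). \tag{2.4}
$$
Put $\varphi_s=\frac{2s}\nu\operatorname{sech}^2\frac{\sqrt s}2X$. The following proposition gives the classical small solitary waves in the form that we use.

**Proposition 2.1.** *For small $\delta>0$, and for $s$ in a neighborhood of $4$ independent of $\delta$, equation (2.4) has an even solution $Q_s$, smooth in $s$ and holomorphic in $|\operatorname{Im}X|<1$, such that for all $j,l\geq 0$*
$$
\big|\partial^j\partial_s^l\big(Q_s-(\varphi_s,\varphi_s)\big)\big|\le C_{jl}\,\delta\, e^{-\frac32|\operatorname{Re}X|}\qquad\text{for }|\operatorname{Im}X|\le\tfrac34 .
$$

Since $\delta$ is free, it suffices to perturb $Q_4$. The velocity jump at its crest is $\delta^2\big(\frac8\nu(h_1^{-1}+h_2^{-1})+O(\delta)\big)\ne0$. We measure perturbations by
$$
[w]_\sigma=\|w\|_{\mathcal H^4_\sigma}+\|e^{X/2}w\|_{\mathcal H^4_\sigma}.
$$
Our main result is the following.

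**Theorem 2.2.** *Let $0<\sigma\le\frac12$. There exist positive constants $\delta_0,\varepsilon_0,\mu,c,C$ with the following property. If $0<\delta\le\delta_0$ and $0<\varepsilon:=[w_0]_\sigma\le\varepsilon_0$, then (2.3) with $U|_{\tau=0}=Q_4+w_0$ has a unique solution $U\in C([0,T];\mathcal H^4_{\sigma/4})$, where $T=c/\varepsilon$. It has the form*
$$
U(X,\tau)=Q_{s(\tau)}(X-y(\tau))+w(X-y(\tau),\tau),\qquad s(0)=4,\quad y(0)=0,
$$
*and for $0\le\tau\le T$ we have*
$$
\|w(\tau)\|_{\mathcal H^2_{\sigma/2}}\le C\varepsilon,\qquad
\|e^{X/2}w(\tau)\|_{\mathcal H^2_{\sigma/2}}+|\dot s|+|\dot y-s|\le C\varepsilon e^{-\mu\tau}.
$$

**Remark 2.3.** The existence of the solution is part of the conclusion, and no a priori bound is assumed. In physical variables the time span is $c\,\delta^{-3}\varepsilon^{-1}$; we do not claim that it is optimal. With $s_+=s(T)$ and $y_+=y(T)-s_+T$, the theorem gives
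$$
\sup_{X\ge(s_+-\mu)\tau}\big|U(X,\tau)-Q_{s_+}(X-s_+\tau-y_+)\big|\lesssim\varepsilon e^{-\mu\tau/2}.
$$
Thus an exact solitary wave re-emerges at $\tau=T$, up to an error which is exponentially small in $1/\varepsilon$.

The linearization of (2.3) around $Q=Q_4$, in the frame of the wave, is
$$
\partial_\tau V=\mathscr LV,\qquad \mathscr L=\partial\big(\delta^{-2}+4-F'(Q)\big). \tag{2.5}
$$

**Theorem 2.4.** *Let $0<\sigma\le\frac12$. There exist positive constants $\delta_0,\mu,C$ such that, if $0<\delta\le\delta_0$ and $[V_0]_\sigma<\infty$, then (2.5) has a unique solution $V\in C([0,\infty);\mathcal H^4_{\sigma/4})$ with $V(0)=V_0$. There are constants $a_1,a_2$ such that*
$$
V=a_2\,\partial_sQ-(a_1+a_2\tau)\,\partial Q+w
$$
*and, with $\sigma'=\sigma-C\delta^2$,*
$$
|a_1|+|a_2|+\|w(\tau)\|_{\mathcal H^2_{\sigma'}}+e^{\mu\tau}\|e^{X/2}w(\tau)\|_{\mathcal H^2_{\sigma'}}\le C[V_0]_\sigma\qquad\text{for all }\tau\ge0 .
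$$

The last theorem involves neither weights nor analyticity.

**Theorem 2.5.** *For small $\delta$, the equation $\mathscr Lw=\lambda w$ with $\operatorname{Re}\lambda\ne0$ has no nonzero complex solution $w\in H^3\times H^2$.*

## 3. Linear dispersion relation

For $\zeta=0$ we have $u_2=D_x\coth(h_2D_x)q$ and $u_1=-D_x\coth(h_1D_x)q$. Hence $u=L(D_x)q$, where
$$
L(k)=\rho_1k\coth(h_1k)+\rho_2k\coth(h_2k)=1+2k^2+O(k^4).
$$
In a strip $|\operatorname{Im}k|\le\beta$ with $\beta<1$ small, $L$ is holomorphic, $\operatorname{Re}L\simeq|L|\simeq\langle k\rangle$, and $L'$ is bounded. We put $J=L^{1/2}$. The angular frequency is $\omega(k)=k/J(k)=k-k^3+O(k^5)$.

In the scaled variable, $L$ and $J$ stand for $L(\delta D)$ and $J(\delta D)$, and we write
$$
F(U)=\delta^{-2}AU+\mathcal N(U),\qquad A(\zeta,u)=(L^{-1}u,\zeta).
$$

**Lemma 3.1.** *Let $\delta$ be small, $\xi\in\mathbf R$, $0\le b\le\frac12$, and $k=\delta(\xi+ib)$. Then*
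$$
4b+\delta^{-3}\operatorname{Im}(k-\omega(k))\gtrsim b\,\frac{\langle\xi\rangle^2}{L(\delta\xi)^2},\qquad 4b+\delta^{-3}\operatorname{Im}(k+\omega(k))\gtrsim b\,\delta^{-2}.
$$

**Proof.** Both $J$ and $\omega^2=k/(\rho_1\coth h_1k+\rho_2\coth h_2k)$ increase for $k>0$. Hence $0\le\omega'\le1/J$ on $\mathbf R$, and $1-\omega'\gtrsim k^2/\langle k\rangle^2$. By Taylor's formula, the two left-hand sides equal
$$
b\Big\{4+\delta^{-2}\big(1\mp\omega'(\delta\xi)\big)\pm\tfrac{b^2}6\omega'''(\delta\xi)+O(\delta^2)\Big\}.
$$
Since $\omega'''(0)=-6$, the third term is at most $\frac12$ in absolute value for small $|\delta\xi|$. For the other values of $\xi$, the second term is comparable to $\delta^{-2}$ and dominates. ∎

The limiting equation for right-going waves is $\partial_\tau r+\partial^3r+\frac{3\nu}4\partial(r^2)=0$, whose solitons are $\varphi_s(X-s\tau)$. Its linearization around $\varphi=\varphi_4$ is generated by
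$$
\mathscr A=\partial\big(-\partial^2+4-\tfrac{3\nu}2\varphi\big).
$$
Let $L^2_+$ be the space with the norm $\|r\|_+=\|e^{X/2}r\|_{L^2}$. The following is [17, Theorem 4.2] with speed $4$ and weight exponent $\frac12<\sqrt{4/3}$. The spectral hypothesis of that theorem is verified in [17] for the KdV equation.

**Proposition 3.2** (Pego and Weinstein). *The operator $\mathscr A$ generates a strongly continuous semigroup on $L^2_+$. Zero is an isolated eigenvalue, whose generalized eigenspace is spanned by $\partial\varphi$ and $\partial_s\varphi$. If $\Pi r=\pi_1(r)\partial\varphi+\pi_2(r)\partial_s\varphi$ is the spectral projection, then $e^{\tau\mathscr A}(1-\Pi)$ decays exponentially in operator norm.*

It follows that $e^{\tau(\mathscr A-\Pi)}$ decays exponentially on the whole of $L^2_+$. Therefore
$$
\mathcal Q(r)=\int_0^\infty\|e^{\tau(\mathscr A-\Pi)}r\|_+^2\,d\tau
$$
is a bounded nonnegative quadratic form. For regular solutions of $\partial_\tau r=(\mathscr A-\Pi)r+R$ it satisfies
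$$
\frac d{d\tau}\mathcal Q(r)\le-\|r\|_+^2+C\|r\|_+\|R\|_+ . \tag{3.1}
$$

## 4. Analysis of related operators

### 4.1. Multilinear estimates

We call a $d$-linear Fourier multiplier $T$ *admissible* if its symbol $b(k_1,\dots,k_d)$ is holomorphic and bounded on $\{\sum|\operatorname{Im}k_j|<\beta\}$. We put $|T|=\sup|b|$, and we allow $\beta$ to be decreased finitely many times.

An *admissible series* is a sum of such operators in which the norms of the terms of degree $d$ add up to at most $C^d$. Products, compositions, and derivatives of admissible series are admissible. In the variable $X$ the symbols become $b(\delta\xi_1,\dots,\delta\xi_d)$.

A *weight* is a positive function $g$ with $|g'|\le3g$ and $|g^{(j)}|\le C_jg$ for all $j$. We put
$$
\|f\|_{\alpha,\theta}=\|\langle D\rangle^\alpha L^{-\theta}f\|_{L^2},\qquad\|f\|_\alpha=\|f\|_{\alpha,0}.
$$

**Lemma 4.1.** *The following hold uniformly for small $\delta$.*

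1. *Multiplication by a function which is bounded with all its derivatives is bounded for $\|\cdot\|_{\alpha,\theta}$. For a weight $g$,*
$$
\|g\,\partial f\|_{\alpha,\theta}\lesssim\|gf\|_{\alpha+1,\theta},\qquad\|gL^{\theta'}f\|_{\alpha,\theta}\simeq\|gf\|_{\alpha,\theta-\theta'}.
$$
2. *Let $0\le\theta\le1$ and $\alpha\ge\theta+1$. Let $g\lesssim g_1g_2g_3$ be weights, and $g_j=1$ for $j>\min(d,3)$. If $T$ is admissible of degree $d$, then*
$$
\|gT(f_1,\dots,f_d)\|_{\alpha,\theta}\le C^d|T|\prod_j\|g_jf_j\|_{\alpha,\theta}.
$$
*For $j=2,3$, the norm of $g_jf_j$ may be replaced by its $W^{l,\infty}$ norm with $l\ge\alpha$.*

**Proof.** We omit the indices of the norm. The function $v(\xi)=\langle\xi\rangle^\alpha L(\delta\xi)^{-\theta}$ satisfies $v(\xi)\lesssim\langle\xi-\xi'\rangle^Cv(\xi')$. Hence multiplication by a Schwartz function $\psi$ is bounded, and Plancherel's theorem gives $\int\|\psi(\cdot-y)f\|^2dy\simeq\|f\|^2$ if $\psi\ne0$.

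Put $\phi_y=\operatorname{sech}8(X-y)$. After translation by $y$, the functions $\phi_y^{1/2}(g/g(y))^{\pm1}$ form a bounded set of Schwartz functions. Therefore
$$
\|gf\|^2\simeq\int g(y)^2\|\phi_y^lf\|^2dy\qquad\text{for each }l\ge1 . \tag{4.1}
$$
This gives the assertion on multiplication, and then the one on $\partial f$.

Under the assumptions of 2, we have $v(\xi_1+\dots+\xi_d)\lesssim d^\alpha\sum v(\xi_j)$ and $\|\hat f\|_{L^1}\lesssim\|f\|$. Young's inequality thus proves 2 without weights. For $j\le3$ write
$$
f_j=\tfrac12\sum_\pm e^{\pm8(X-y)}\phi_yf_j .
$$
Moving the exponentials through $T$ shifts three arguments of its symbol by $\mp8i\delta$, which is allowed. The resulting exponential factor, multiplied by $\phi_y^4$, is uniformly Schwartz. Hence
$$
\|\phi_y^4T(f_1,\dots,f_d)\|\le C^d|T|\prod_{j\le3}\|\phi_yf_j\|\prod_{j>3}\|f_j\|.
$$
We insert this in (4.1) and take the supremum in $y$ of $g_j(y)\|\phi_yf_j\|$ for $j=2,3$. This proves 2. The same argument applies to $L^{\theta'}$, because $|L(\delta(\xi\pm8i))|\simeq L(\delta\xi)$, and gives the remaining assertion of 1. ∎

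In particular, $g\lesssim\tilde g$ implies $\|gf\|_{\alpha,\theta}\lesssim\|\tilde gf\|_{\alpha,\theta}$ for any two weights.

### 4.2. Expansion of the fluxes

In the next lemma we use the physical variable $x$.

**Lemma 4.2.** *There are admissible series $\mathcal P(p,f)[u]$ and $\mathcal B(p,f)[u,u]$, respectively linear and quadratic in $u$, with $\mathcal P(0,0)=0$ and the following property. Let $\Theta$ be a real change of variable with $\Theta'=1+p$, and write $\tilde\zeta=\zeta\circ\Theta$, and so on. If $p$ and $L\tilde\zeta$ are small in $H^2$, then*
$$
L\tilde q=\tilde u+\mathcal P(p,L\tilde\zeta)[\tilde u],\qquad\tilde B=\mathcal B(p,L\tilde\zeta)[\tilde u,\tilde u].
$$
*For $p=0$, the bilinear terms of $\mathcal P$ and $\mathcal B$ have symbols equal to $\nu$ and $\nu/2$, respectively, at the origin.*

**Proof.** In (2.1) we replace $x$ and $x'$ by $\Theta(x)$ and $\Theta(x-a)$. Then $x-x'$, $z-z'$, and $z+z'$ become $a(1+S_1)$, $aS_2$, and $S_3$, where
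$$
S_1=\int_0^1p(x-\theta a)\,d\theta,\qquad S_2=\int_0^1\tilde\zeta'(x-\theta a)\,d\theta,\qquad S_3=\tilde\zeta(x)+\tilde\zeta(x-a).
$$
The denominator in $G$ equals $2\prod_\pm\sinh\frac{\pi a(1+S_1\pm iS_2)}{2H}$. The numerator does not vanish for real $a$ and small complex $S=(S_1,S_2,S_3)$, because $0<h_2<H$. Thus $G$, $G_x$, and $G_z$ are holomorphic in $S$ on a fixed polydisc. Each has there the form
$$
c(S)\,a^{-1}\mathbf 1_{|a|<1}+O\big((1+|\log|a||)\,e^{-2\beta|a|}\big).
$$

We expand in powers of $S$. By Cauchy's estimates, a coefficient $K(a)$ of order $d$ has a Fourier transform which is holomorphic and bounded by $C^{d+1}$ in $|\operatorname{Im}k|<\beta$. Each term of the expansion is an average, over $\theta_j\in[0,1]$, of expressions
$$
{\rm p.v.}\!\int K(a)\prod_jf_j(x-\theta_ja)\,da .
$$
Such an expression has the admissible symbol $\hat K(\sum\theta_jk_j)$. Hence $\tilde q$ and $\tilde u_j$ are admissible series in $(p,\tilde\zeta,\tilde\zeta')$, linear in $\tilde\gamma$. The same holds for $\tilde q'$, since $q_x={\rm p.v.}\int(G_x+\zeta_xG_z)\gamma$. It then holds for $L\tilde q=L(1-\partial_x^2)^{-1}(\tilde q-\partial_x\tilde q')$. Moreover, $\tilde\zeta$ and $\tilde\zeta'$ are obtained from $L\tilde\zeta$ by admissible multipliers.

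For $p=\zeta=0$, the map $\gamma\mapsto u$ has the symbol
$$
\frac{\rho_1\coth h_1k+\rho_2\coth h_2k}{\coth h_1k+\coth h_2k},
$$
which lies in $[\rho_1,\rho_2]$ for real $k$ and has an admissible inverse. A Neumann series therefore expresses $\tilde\gamma$ through $\tilde u$. Substitution gives $\mathcal P$ and $\mathcal B$.

The symbols at the origin are found by evaluating on constants. In that case $u_2=q/(h_2+\zeta)$ and $u_1=-q/(h_1-\zeta)$, so that $q=u+\nu\zeta u+\cdots$ and $B=\frac\nu2u^2+\cdots$. ∎

In the scaled variables, with $U=(\zeta,u)$, we put
$$
\mathcal N_p(U)=\big(\delta^{-2}L^{-1}\mathcal P(p,\delta^2L\zeta)[u],\ \mathcal B(p,\delta^2L\zeta)[u,u]\big).
$$
Then $\mathcal N=\mathcal N_0$, and
$$
F(U)\circ\Theta=\delta^{-2}A(U\circ\Theta)+\mathcal N_p(U\circ\Theta). \tag{4.2}
$$
For a bilinear admissible symbol, divided differences give $b(k)-b(0)=k_1b_1(k)+k_2b_2(k)$ with admissible $b_j$. Hence the components of $\mathcal N=(\mathcal N^1,\mathcal N^2)$ satisfy
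$$
L\mathcal N^1=\nu\,(L\zeta)\,u+O(\delta),\qquad\mathcal N^2=\tfrac\nu2u^2+O(\delta). \tag{4.3}
$$
Here $O(\delta)$ consists of $\delta$ times admissible bilinear terms in which one factor is differentiated once, and of $\delta^2$ times an admissible series in $(L\zeta,u)$ of degree at least three.

### 4.3. Complex curves

Put $m=\operatorname{sech}(X/2)$ and $\chi=2(1+\tanh(X/2))$, so that $\chi'=m^2$ and $0<\chi<4$. For $0<\sigma\le\frac12$ and $1\le\kappa\le\delta^{-1}$, define
$$
\Omega_\sigma=\{Z\in\mathbf C:\ |\operatorname{Im}Z|<\bar\sigma(\operatorname{Re}Z)\},\qquad\bar\sigma=\sigma+\delta^2\kappa\chi .
$$
Let $\mathcal H^j(\Omega_\sigma)$ be the Hardy space of holomorphic functions, real on $\mathbf R$, whose derivatives up to order $j$ are bounded in $L^2$ on the curves $\operatorname{Im}Z=\theta\bar\sigma(\operatorname{Re}Z)$, $|\theta|<1$. We denote the trace on the upper boundary by
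$$
f^\sharp(X)=f(X+i\bar\sigma(X)),\qquad\text{and put}\qquad p=i\bar\sigma'=i\delta^2\kappa m^2 .
$$

We use two standard facts, also for the function $e^{Z/2}f$.

- The $L^2$ norm of $f$ on any graph of slope at most $1$ in $\overline{\Omega_\sigma}$ is $\lesssim\|f^\sharp\|_{L^2}$. This is Carleson's embedding theorem [8], after a bi-Lipschitz conformal change of variable. It also holds for straight strips.
- At a fixed distance from the boundary, the same bound holds for all derivatives of $f$, by Cauchy's formula.

**Lemma 4.3.** *On a bounded subset of $\mathcal H^3(\Omega_\sigma)\times\mathcal H^2(\Omega_\sigma)$, and for small $\delta$, $F$ is an analytic map into the same space, and*
$$
F(U)^\sharp=\delta^{-2}AU^\sharp+\mathcal N_p(U^\sharp).
$$

**Proof.** For complex $\lambda$ with $|\operatorname{Re}\lambda|+|\operatorname{Im}\lambda|<1$, the curve $\Theta_\lambda=X+\lambda\bar\sigma(X)$ lies in $\Omega_\sigma$. Let $\Psi(\lambda,X)$ be the right-hand side of (4.2) for $\Theta=\Theta_\lambda$. By Lemma 4.1 it is bounded and holomorphic in $\lambda$, with values in $H^3\times H^2$.

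For real $\lambda$ we have $\Psi=F(U)\circ\Theta_\lambda$, so that
$$
(1+\lambda\bar\sigma')\partial_\lambda\Psi=\bar\sigma\,\partial\Psi .
$$
This identity persists for complex $\lambda$. On the imaginary axis it is the Cauchy–Riemann equation for the function $\Theta_\lambda(X)\mapsto\Psi(\lambda,X)$, which therefore extends $F(U)$ to $\Omega_\sigma$. We conclude by letting $\lambda\to i$. ∎

Translation invariance gives $\partial_ZF(U)=F'(U)\partial_ZU$. Writing $U_Z=(1+p)^{-1}\partial U^\sharp$, we obtain for $U$ with one more derivative
$$
(\partial_ZF(U))^\sharp=\delta^{-2}AU_Z+\mathcal N_p'(U^\sharp)U_Z . \tag{4.4}
$$

## 5. Solitary waves

**Proof of Proposition 2.1.** Put $c_s=1+\delta^2s$ and $f=L\zeta$. Equation (2.4) is equivalent to
$$
f=R_\delta\big(c_sL\mathcal N^1+\mathcal N^2\big),\qquad u=R_\delta\big(\mathcal N^1+c_s\mathcal N^2\big),\qquad R_\delta=\delta^2(c_s^2-L^{-1})^{-1}. \tag{5.1}
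$$
We work in the space of even pairs $(f,u)$ with $\cosh(\frac32X)(f,u)\in\mathcal H^2_1$. Admissible operators commute with translations, so Lemma 4.1 applies on each horizontal line. The map $\mathcal N$ commutes with the reflection $X\mapsto-X$.

Let $R_0=\frac12(s+D^2)^{-1}$. For $s$ near $4$ and $|\operatorname{Im}\xi|\le\frac32$, the symbols satisfy $R_\delta-R_0=O(\delta^2)$. Indeed, for small $|\delta\xi|$ we have
$$
R_\delta^{-1}=2(s+\xi^2)+O(\delta^2\langle\xi\rangle^4),
$$
and otherwise both symbols are $O(\delta^2)$.

Since $R_0$ gains two derivatives, (4.3) shows that (5.1) is an $O(\delta)$ perturbation of
$$
f=u=R_0\big(\nu fu+\tfrac\nu2u^2\big).
$$
This holds uniformly on bounded sets of the complexified space and for complex $s$ near $4$, and hence also for derivatives.

The limit system has the solution $f=u=\varphi_s$. Its linearization is a compact perturbation of the identity. An element of the kernel satisfies $f=u$ and $(s-\partial^2-\frac{3\nu}2\varphi_s)u=0$. It is thus a multiple of the odd function $\partial\varphi_s$, and so vanishes. The implicit function theorem gives $Q_s$, and Cauchy's estimates give the stated bounds. ∎

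## 6. Energy estimates

We look for $U$ in the form given in Theorem 2.2, and write $w=(\zeta,u)$ and $r=(\zeta+u)/2$. By (2.4), equation (2.3) becomes
$$
\partial_\tau w=\partial\big[(\delta^{-2}+\dot y)w-F(Q_s+w)+F(Q_s)\big]+\mathfrak m,\qquad\mathfrak m=(\dot y-s)\partial Q_s-\dot s\,\partial_sQ_s . \tag{6.1}
$$
We close the system by
$$
\dot y=s-\pi_1(r),\qquad\dot s=\pi_2(r). \tag{6.2}
$$

Let $\eta\in(0,1]$ be a parameter, which will bound the size of $w$. We put
$$
n=(m^2+\eta)^{1/2},\qquad\sigma(\tau)=\sigma-4\kappa\delta^2-\kappa\eta\tau ,
$$
and take traces on the upper boundary of $\Omega_{\sigma(\tau)}$. The function $n$ is a weight, uniformly in $\eta$.

For a pair of functions of the real variable $X$, define
$$
\mathcal W(\zeta,u)=\big(\zeta+J^{-1}u,\ \zeta-J^{-1}u,\ \delta^2n^2J\zeta\big).
$$
The first two components diagonalize the equations at rest. The third provides the additional half derivative of $\zeta$ required by the Kelvin–Helmholtz term, with a coefficient which bounds the velocity jump. By Lemma 4.1, for the weights $g$ used below,
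$$
\|g\mathcal W(\zeta,u)\|_\alpha\simeq\|g\zeta\|_\alpha+\|gu\|_{\alpha,1/2}+\delta^2\|gn^2\zeta\|_{\alpha,-1/2}. \tag{6.3}
$$

We write $W=\mathcal Ww^\sharp=(r_+,r_-,Y)$. In the rest of this section $g$ is either $1$ or $e^{X/2}$. We put
$$
E_g=\|gW\|_{H^3}^2,\qquad N_g=\|gnW\|_{7/2},
$$
and write $E$ and $E_+$ for $E_g$ in the two cases. We also use
$$
M=\|e^{X/2}W\|_{7/2,1/2},\qquad\mathcal D=\|e^{X/2}W\|_{4,1}^2+\delta^{-2}\|e^{X/2}r_-\|_3^2 ,
$$
which satisfy $E_+\lesssim M^2\lesssim\mathcal D$.

**Proposition 6.1.** *There are constants $\kappa,\delta_0,\eta_0,\mu,C$ with the following property. Let $\delta\le\delta_0$ and $\eta\le\eta_0$. Let $(w,s,y)$ be a regular solution of (6.1)–(6.2) on an interval $[0,T]$ on which*
$$
\sigma(\tau)\ge\sigma/2,\qquad E^{1/2}+E_+^{1/2}+|s-4|\le\eta . \tag{6.4}
$$
*Then*
$$
E_+(\tau)\le Ce^{-2\mu\tau}E_+(0),\qquad E(\tau)\le Ce^{C\eta\tau}\big(E(0)+E_+(0)\big).
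$$

We divide the proof into four parts. Until $\kappa$ is fixed, we assume $\delta\kappa\le1$, and constants are independent of $\kappa$ unless they are written $C_\kappa$. Note that
$$
|\dot y-s|+|\dot s|\lesssim\|r\|_+\lesssim E_+^{1/2}\le\eta .
$$

### 6.1. The equations on the boundary

In Sections 6.1 and 6.2 we omit the symbol $\sharp$. We write $Q=Q_s$, and $U=Q+w=(\zeta_U,u_U)$.

The motion of the boundary contributes $-i\kappa\eta w_Z$ to $\partial_\tau w$. We have
$$
(\delta^{-2}+\dot y-i\kappa\eta)w_Z=(\delta^{-2}+\dot y)\partial w+\kappa n^2Dw+h\,\partial w,
$$
where
$$
h=-i\kappa\,\frac{m^2(\delta^2\dot y-p)-\eta p}{1+p}.
$$
The function $h$ is $O(\delta^2\kappa^2m^2)=O(n^2)$, together with all its derivatives. By (4.4),
$$
\partial_\tau w=(\delta^{-2}+\dot y)\partial w-\delta^{-2}A\partial w+\kappa n^2Dw+f^1+f^2+f^3+f^4+\mathfrak m,
$$
where
$$
\begin{aligned}
f^1&=h\,\partial w, & f^2&=-\big(\mathcal N_p'(U)-\mathcal N_p'(0)\big)w_Z,\\
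f^3&=-\big(\mathcal N_p'(U)-\mathcal N_p'(Q)\big)Q_Z, & f^4&=i\kappa A(m^2w_Z)-\mathcal N_p'(0)w_Z .
\end{aligned}
$$
Applying $\mathcal W$, and with $\Sigma=\operatorname{diag}(1,-1,0)$, we obtain
$$
\partial_\tau W=\big(\dot y+\delta^{-2}(1-\Sigma J^{-1})\big)\partial W+\kappa n^2DW+\mathcal R . \tag{6.5}
$$
Here $\mathcal R=\mathcal W(f^1+\dots+f^4+\mathfrak m)+(\mathcal C,-\mathcal C,\mathcal C_Y)$, with
$$
\begin{aligned}
\mathcal C&=\kappa[J^{-1},m^2]Du,\\
\mathcal C_Y&=-n^2\partial J^{-1}u-(1+\delta^2\dot y)(m^2)'J\zeta+\delta^2\kappa n^2\big([J,m^2]D\zeta-(Dm^2)J\zeta\big).
\end{aligned}
$$

### 6.2. The remainder

**Lemma 6.2.** *Under (6.4), we have $\|gn^{-1}\mathcal R\|_{5/2}\le CN_g+C_\kappa M$, where $C$ is independent of $\kappa$.*

**Proof.** By (6.3), for each pair $f=(f_1,f_2)$ we have to estimate the three quantities
$$
\text{(a) }\|gn^{-1}Lf_1\|_{5/2,1},\qquad\text{(b) }\|gn^{-1}f_2\|_{5/2,1/2},\qquad\text{(c) }\delta^2\|gnLf_1\|_{5/2,1/2}.
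$$
We have $n^{-2}\le m^{-2}$ and $n^{-2}\le\eta^{-1}$. Using the first bound for $Q$ and the second for $w$, we get
$$
\|n^{-2}L\zeta_U\|_{5/2,1}+\|n^{-2}u_U\|_{5/2,1/2}+\|L\zeta_U\|_{5/2,1/2}\lesssim1 . \tag{6.6}
$$
The same bound holds for $Q+\theta w$, $0\le\theta\le1$. Below, $T$ denotes admissible series whose additional arguments, $p$ and $\delta^2L\zeta_U$, are not displayed. These arguments are $O(\delta)$ in $\|\cdot\|_{5/2,1/2}$, so the series converge. We also note that $\|gn\mathcal Ww_Z\|_{5/2}\lesssim N_g$ and $gm\lesssim e^{X/2}$.

*The term $f^1$.* Since $h/n^2$ is bounded with its derivatives, this term contributes $O(N_g)$.

*The term $f^2$.* Write $w_Z=(\zeta_Z,u_Z)$. Since $\mathcal P$ is linear and $\mathcal B$ is quadratic in $u$,
$$
Lf^2_1=T(u_Z,L\zeta_U)+T(L\zeta_Z,u_U),\qquad f^2_2=T(u_Z,u_U)+\delta^2T(L\zeta_Z,u_U,u_U).
$$
We apply Lemma 4.1 with the following weights on the displayed arguments.

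| Quantity | First term | Second term |
|---|---|---|
| (a) | $gn,\ n^{-2}$ | $gn,\ n^{-2}$ |
| (b) | $gn,\ n^{-2}$ | $gn^3,\ n^{-2},\ n^{-2}$ |
| (c) | $gn,\ 1$ | $gn^3,\ n^{-2}$ |

The factors coming from $U$ are bounded by (6.6). Those coming from $w_Z$ are bounded by
$$
\|gn\zeta_Z\|_{5/2}+\|gnu_Z\|_{5/2,1/2}+\delta^2\|gn^3\zeta_Z\|_{5/2,-1/2}\lesssim N_g .
$$
The second term of $f^2_2$ is the Kelvin–Helmholtz term. The estimate works because it is quadratic in $u_U$.

*The term $f^3$.* It equals $-\int_0^1\mathcal N_p''(Q+\theta w)[w,Q_Z]\,d\theta$. Each term of $(Lf^3_1,f^3_2)$ contains a factor $L\zeta$ or $u$, a factor coming from $Q_Z$, and no negative power of $\delta$. We use the norm $\|\cdot\|_{5/2,1/2}$, with the weights $gn$ and $n^{-2}$ on these two factors. Since $\|gnL\zeta\|_{5/2,1/2}\lesssim\|gn\zeta\|_3$, the quantities (a)–(c) are $O(N_g)$.

*The term $f^4$.* Here $Lf^4_1=\kappa T(u_Z,m^2)$ and $f^4_2=i\kappa m^2\zeta_Z$. We use the weights $gm$ and $m^{-2}$, and the last assertion of Lemma 4.1. Then (a) and (b) are bounded by a constant times
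$$
\kappa\|gmu\|_{7/2,1}+\kappa\|gm\zeta\|_{7/2,1/2}\lesssim\kappa M .
$$
The quantity (c) is $\lesssim\delta^2\kappa\|gnu\|_{7/2,1/2}\lesssim N_g$.

*The term $\mathfrak m$.* By Proposition 2.1 it contributes $O(E_+^{1/2})=O(M)$.

*The commutators.* We have $[J^{\pm1},m^2]Df=T\big(J^{\pm1}f,(1-\delta^2\partial^2)Dm^2\big)$, where $T$ is bilinear with the symbol
$$
\frac{k_1J(k_1)^{\mp1}}{1+k_2^2}\int_0^1(J^{\pm1})'(k_1+\theta k_2)\,d\theta .
$$
This symbol is admissible by Peetre's inequality, and the second argument of $T$ is $O(m^2)$ with its derivatives. Hence $\mathcal C$ and the last two terms of $\mathcal C_Y$ contribute at most
$$
C_\kappa\big(\|gmJ^{-1}u\|_{5/2}+\|gmJ\zeta\|_{5/2}\big)\le C_\kappa M .
$$
The first term of $\mathcal C_Y$ contributes $O(N_g)$. ∎

### 6.3. Dissipation

Because $\chi$ is holomorphic, a trace $f^\sharp$ extends holomorphically to the strip $-\sigma(\tau)<\operatorname{Im}X<0$. For a function $f$ on this strip, write $f^\flat(X)=f(X-i\sigma(\tau))$. Then
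$$
\hat f(\xi)=e^{-\sigma(\tau)\xi}\,\widehat{f^\flat}(\xi),\qquad(w^\sharp)^\flat(X)=w\big(X+i\delta^2\kappa\chi(X-i\sigma(\tau))\big). \tag{6.7}
$$
The last curve is within $O(\delta^2\kappa)$ of the real axis. Hence all derivatives of $g(w^\sharp)^\flat$ are $O(E_g^{1/2})$ in $L^2$. The weight $n$ is holomorphic in $|\operatorname{Im}X|\le\frac12$, and $|n(X+i\theta)|\simeq n(X)$ there.

Put $f=gnW$. By Leibniz's rule and one integration by parts,
$$
\operatorname{Re}(gn^2DW,gW)_{H^3}=(Df,f)_{H^3}+O(\|f\|_3^2).
$$
Separating positive and negative frequencies, we get
$$
(Df,f)_{H^3}\le-cN_g^2+C\|f\|_3^2+C\|\mathbf 1_{D>0}f\|_{7/2}^2 .
$$
By (6.7), $\|\mathbf 1_{D>0}f\|_{7/2}\lesssim\|f^\flat\|_{L^2}$. Since $gn\lesssim e^{X/2}+\sqrt\eta\,g$, both $\|f\|_3^2$ and $\|f^\flat\|_{L^2}^2$ are $O(E_++\eta E_g)$. Therefore
$$
\operatorname{Re}(gn^2DW,gW)_{H^3}\le-cN_g^2+C(E_++\eta E_g). \tag{6.8}
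$$
By Leibniz's rule and the duality of $H^{-1/2}$ and $H^{1/2}$, we also have
$$
|(g\mathcal R,gW)_{H^3}|\lesssim\|gn^{-1}\mathcal R\|_{5/2}\,N_g .
$$

We now take the $H^3$ inner product of $g$ times (6.5) with $gW$. In view of (6.8) and Lemma 6.2, we can **fix $\kappa$** so large that $-c\kappa N_g^2$ absorbs all the terms containing $N_g$.

The first operator on the right-hand side of (6.5) is skew-symmetric when $g=1$. When $g=e^{X/2}$, its symbol is evaluated at $\xi+i/2$. By Lemma 3.1 it then contributes at most $-c\mathcal D+C\eta E_+$; the component $Y$ is simply damped at the rate $(\delta^{-2}+\dot y)/2$. We arrive at
$$
\frac{dE}{d\tau}\le CM^2+C\eta E,\qquad\frac{dE_+}{d\tau}+c\mathcal D\le CM^2 . \tag{6.9}
$$

### 6.4. Low frequencies

From now on $\zeta$, $u$, and $r$ are the functions on the real axis. We have $(\zeta-u)^\sharp=r_-+(J^{-1}-1)u^\sharp$, and $|J(k)^{-1}-1|\lesssim|k|$. The interior estimates thus give, for each $j$,
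$$
\|e^{X/2}(\zeta-u)\|_j\lesssim\delta\mathcal D^{1/2},\qquad\|e^{X/2}w\|_j\lesssim E_+^{1/2},\qquad\|w\|_j\lesssim\eta . \tag{6.10}
$$

Let $1\le\Lambda\le\delta^{-1}$. For $|\xi|\ge\Lambda$ we have $\langle\xi\rangle/L(\delta\xi)\gtrsim\Lambda$. These frequencies therefore contribute at most $C\Lambda^{-1}\mathcal D$ to $M^2$.

By (6.7), the frequencies $|\xi|\le\Lambda$ contribute at most $C_\Lambda\|W^\flat\|_+^2$. Moreover, by (6.7) and (6.10),
$$
\|W^\flat\|_+\lesssim\|w\|_++\delta^2E_+^{1/2}\lesssim\|r\|_++\delta\mathcal D^{1/2}.
$$
Hence
$$
M^2\le C\Lambda^{-1}\mathcal D+C_\Lambda\big(\|r\|_+^2+\delta^2\mathcal D\big). \tag{6.11}
$$

Averaging the two components of (6.1), we obtain
$$
\partial_\tau r=\dot y\,\partial r+\frac{1-L^{-1}}{2\delta^2}\,\partial u-\frac12\sum_{j=1,2}\Big(\partial\big[\mathcal N^j(Q_s+w)-\mathcal N^j(Q_s)\big]-\mathfrak m_j\Big).
$$
We compare the terms with their KdV limits.

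- We have $(1-L^{-1})/(2\delta^2)=-\partial^2+O(\delta^2D^4)$, and $u=r-(\zeta-u)/2$.
- By (4.3) and Proposition 2.1, the two differences in brackets are $\nu\varphi(\zeta+u)$ and $\nu\varphi u$ to leading order. Their average is $\frac{3\nu}2\varphi r$, up to a multiple of $\varphi(\zeta-u)$.
- By (6.2), the average of $\mathfrak m_1$ and $\mathfrak m_2$ is $-\Pi r$ to leading order.

Each error contains either $\zeta-u$, or a factor $O(\delta+\eta)$ times finitely many derivatives of $w$. By Lemma 4.1 and (6.10),
$$
\partial_\tau r=(\mathscr A-\Pi)r+R,\qquad\|R\|_+\lesssim(\delta+\eta)\mathcal D^{1/2}. \tag{6.12}
$$

Put $\mathscr E=E_++K\mathcal Q(r)$. By (3.1), (6.9), (6.11), and (6.12),
$$
\frac{d\mathscr E}{d\tau}+c\mathcal D\le\big(C\Lambda^{-1}+C_\Lambda\delta^2+CK(\delta+\eta)\big)\mathcal D+(C_\Lambda-K)\|r\|_+^2 .
$$
We choose $\Lambda$ large, then $K=C_\Lambda$, and then $\delta_0$ and $\eta_0$ small. This gives
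$$
\frac{d\mathscr E}{d\tau}+\frac c2\mathcal D\le0 .
$$
Since $\mathscr E\simeq E_+\lesssim\mathcal D$, we obtain the decay of $E_+$, and also $\int_0^T\mathcal D\,d\tau\lesssim E_+(0)$. The first inequality in (6.9) and Gronwall's lemma give the bound for $E$. This proves Proposition 6.1. ∎

## 7. Construction of the solution

We prove Theorem 2.2 by parabolic regularization. Put $\eta=K_1\varepsilon$, where $K_1$ will be chosen below. Take $\delta_0$ so small that $4\kappa\delta_0^2\le\sigma/4$, and put $T=\sigma/(4\kappa\eta)$. Then $\sigma(\tau)\ge\sigma/2$ on $[0,T]$. The domain $\Omega_{\sigma(0)}$ lies in the strip of half-width $\sigma$, so that $E(0)+E_+(0)\lesssim\varepsilon^2$.

### 7.1. The regularized problem

We add $\iota\,\partial^2w$, with $0<\iota\le\eta$, to the right-hand side of (6.1). Let $\mathcal Y_\tau$ be the space of those $w$ for which both $w$ and $e^{Z/2}w$ belong to $(\mathcal H^3\times\mathcal H^2)(\Omega_{\sigma(\tau)})$.

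By Lemmas 4.1 and 4.3, the right-hand side of (6.1), with (6.2) inserted, is a Lipschitz map of $(w,s)$ on the unit ball of $\mathcal Y_\tau$, with the loss of one derivative. The heat semigroup acts on these spaces, because the contour in the Gaussian convolution can be moved to the boundary curve, on which
$$
\operatorname{Re}(Z-Z')^2\ge\tfrac12|Z-Z'|^2 .
$$
For times $t\le1$ it gains one derivative at the cost of a factor $Ct^{-1/2}$.

Since the domains decrease in time, Duhamel's formula and the contraction principle give a local solution. It continues as long as $w$ stays in a ball of $\mathcal Y_\tau$ of radius less than one and $s$ stays near $4$. The derivatives of $w$ solve linear equations of the same type. Hence the solution is smooth up to the boundary for $\tau>0$, and the energies are continuous at $\tau=0$.

### 7.2. Uniform bounds

By (6.3),
$$
\|g(\mathcal W(\partial_Z^2w)^\sharp-\partial^2W)\|_2\lesssim\delta^2\|gW\|_4+\|gW\|_3 .
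$$
Therefore the viscous term adds at most $C\iota E_g$ to $dE_g/d\tau$. It adds $O(\iota E_+^{1/2})$ to $R$ in (6.12). Since $\iota\le\eta$, Proposition 6.1 remains valid.

As long as (6.4) holds and $\tau\le T$, Proposition 6.1 and (6.2) yield
$$
E^{1/2}+E_+^{1/2}+|s-4|\le C_2\varepsilon ,
$$
with $C_2$ independent of $K_1$ and $\iota$. We choose $K_1=2C_2$ and $\varepsilon_0$ small. The energies control the norm of $\mathcal Y_\tau$. By continuity, the solution exists on $[0,T]$ and satisfies the estimates of Theorem 2.2, uniformly in $\iota$.

### 7.3. Passage to the limit

For fixed $\delta$, the functions $w$ and $\partial_\tau w$ are bounded in $\mathcal H^j_{\sigma/4}$ for every $j$. A subsequence therefore converges in $C([0,T];H^j)$ with the weight $m$, and $(s,y)$ converges uniformly. Lemma 4.1 shows that the nonlinear terms converge in the same weighted spaces. The functionals $\pi_j(r)$ converge by weak convergence in $L^2_+$.

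The limit solves (6.1)–(6.2) and inherits the bounds, by Montel's theorem and Fatou's lemma. This gives a solution of (2.3) with $T=c/\varepsilon$.

Finally, near this solution the right-hand side of (2.3) is an analytic map of the scale $\mathcal H^3_{\sigma'}\times\mathcal H^2_{\sigma'}$. Its Lipschitz constant from the radius $\sigma'$ to a radius $\sigma''<\sigma'$ is at most $C_\delta/(\sigma'-\sigma'')$. Under this condition the abstract Cauchy–Kovalevskaya theorem of T. Nishida [15] gives local uniqueness from any initial time. This proves Theorem 2.2. ∎

## 8. Analysis of the linearized system

**Proof of Theorem 2.4.** Differentiating (2.4), we find $\mathscr L\partial Q=0$ and $\mathscr L\partial_sQ=-\partial Q$. We write
$$
V=w+b_2(\tau)\,\partial_sQ-b_1(\tau)\,\partial Q,\qquad b_1(0)=b_2(0)=0,
$$
and impose $\dot b_1=b_2-\pi_1(r)$ and $\dot b_2=\pi_2(r)$. Then
$$
\partial_\tau w=\mathscr Lw-\pi_1(r)\,\partial Q-\pi_2(r)\,\partial_sQ .
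$$

This is the linearization of (6.1)–(6.2). The arguments of Section 6 apply with $\eta=0$, $n=m$, and $s=\dot y=4$. The only changes are that $U$ is replaced by $Q$ and that $f^3=-\mathcal N_p''(Q)[w,Q_Z]$. No smallness of $w$ is needed, because (6.6) now concerns $Q$ alone. The domain $\Omega_{\sigma-4\kappa\delta^2}$ is independent of time.

The regularized linear problem is globally solvable. For small $\iota$ its solution satisfies
$$
E_+\lesssim e^{-2\mu\tau}[V_0]_\sigma^2,\qquad E\lesssim e^{C\iota\tau}[V_0]_\sigma^2 .
$$
Letting $\iota\to0$, we obtain a global solution with the required bounds.

Since $\pi_j(r)$ decays exponentially, $b_2\to a_2$ and $b_1-a_2\tau\to a_1$ at an exponential rate. We include the differences in $w$. Uniqueness follows as in Section 7.3. ∎

**Proof of Theorem 2.5.** The operator $\mathscr L$ anticommutes with the reflection $X\mapsto-X$, so we may assume $\operatorname{Re}\lambda>0$. We use the unknown $V=(L\zeta,u)\in H^2$, and denote by $\mathcal V$ the operator $\mathcal N'(Q)$ written in this unknown.

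By Lemma 4.1, $\mathcal V$ has norm $O(1)$ on $H^2$ and on the complexification of $\mathcal H^2_{1/2}$. Each of its terms contains a factor coming from $Q$. Hence $e^{X/2}\mathcal V$ is also bounded on both spaces. The eigenvalue equation reads
$$
V=-\mathcal M(D)\mathcal VV,
$$
where
$$
\mathcal M(\xi)=i\xi\big(\lambda-i\xi\,\mathsf B(\xi)\big)^{-1},\qquad\mathsf B(\xi)=4+\delta^{-2}\begin{pmatrix}1&-1\\-L(\delta\xi)^{-1}&1\end{pmatrix}.
$$

By Lemma 3.1, the eigenvalues of $i\xi\mathsf B(\xi)$ have nonpositive real parts for $0\le\operatorname{Im}\xi\le\frac12$. As $|\xi|\to\infty$ in this strip, $\mathcal M$ tends to $-\mathsf B(\infty)^{-1}=O(\delta^2)$. Thus $\mathcal M$ is holomorphic and bounded there.

Let $P=\mathbf 1_{|D|>\Lambda}$, with $\Lambda$ large depending on $\lambda$ and $\delta$. Then $P\mathcal M\mathcal V$ has norm $O(\delta^2)<1$ on both spaces, and
$$
(1+P\mathcal M\mathcal V)PV=-P\mathcal M\mathcal V(1-P)V .
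$$
The function $(1-P)V$ has compactly supported Fourier transform. The Neumann series therefore converges in both spaces, and $V\in\mathcal H^2_{1/2}$.

It follows that $e^{X/2}\mathcal VV\in\mathcal H^2_{1/2}$. By the Paley–Wiener theorem, the same is true of $e^{X/2}V$. Hence the real and imaginary parts of $w$ satisfy the assumption of Theorem 2.4 with $\sigma=\frac14$. The solution $e^{\lambda\tau}w$ of (2.5) then grows at most linearly in $\tau$, which forces $w=0$. ∎
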